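\documentclass[a4paper,12pt]{article}
\usepackage[in]{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\I}{\mathcal I}
\newcommand{\Mt}{\widetilde M}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\im}{\operatorname{Im}}

\title{Magnus representations and low dimensional\\ representations of Torelli groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the irreducible complex representations of the Torelli group of a surface of large genus $g$, closed or with one boundary component, in every range of dimensions linear in $g$. For each $C$ and all sufficiently large $g$, an irreducible representation of dimension at most $Cg$ is either a character, or a $(2g-2)$-dimensional Magnus representation twisted by a character. As a consequence we determine, up to finite index, the composition factors in the same range for all finite index subgroups of the mapping class group which contain the Torelli group. The bound on $g$ does not depend on the index.
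\end{abstract}

\tableofcontents

\section{Introduction}

The mapping class group of a surface is an extension of the integral symplectic group by the Torelli group. The linear representations of the symplectic group are described by superrigidity. What remains mysterious about those of the mapping class group is therefore the way in which the Torelli group can act.

For the full mapping class group of genus $g$, the low dimensional picture is now rather clear. Franks--Handel \cite{fh} and Korkmaz \cite{korkmaz} showed for $g\ge3$ that there is no nontrivial representation below dimension $2g$, and Korkmaz showed that the symplectic representation is the only one in dimension $2g$. Kasahara \cite{kasahara} classified dimension $2g+1$ for $g\ge 7$ by means of crossed homomorphisms. The range was extended to $3g-3$ by Kaufmann--Salter--Zhang--Zhong \cite{kszz} and to $4g-4$ by Brevidelli \cite{brev2}. Kim--Wan \cite{kw} then proved that, for large $g$, the Torelli group acts trivially in every irreducible representation of polynomially bounded dimension.

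Much less is known for subgroups. The passage to subgroups of finite index is proposed in \cite{kszz}, where the obstacle is also pointed out: the known arguments use that all nonseparating Dehn twists are conjugate and satisfy special relations. Serv\'an \cite{servan} and Zhong \cite{zhong} have treated the groups attached to double and triple covers, and Brevidelli \cite{brev1} has given lower bounds for faithful representations of certain subgroups. In the Torelli group the obstacle is at its worst. This group contains no nonseparating twist, its usual generators fall into infinitely many conjugacy classes, it has a large abelianization, and its irreducible representations come in continuous families.

In this paper we classify the low dimensional irreducible representations of the Torelli group itself. They turn out to be exactly the specializations of the classical Magnus representation \cite{suzuki,cpix}, up to characters. This is an analogue of Formanek's characterization of the Burau representation of the braid group \cite{formanek}.

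\subsection{Statement of the classification result}

\subsubsection*{Setting}
Let $S$ be a compact connected oriented surface of genus $g$ with one boundary component, and let $\bar S$ be the closed surface obtained by attaching a disk. Put $H=H_1(S;\Z)$. The Torelli group $\I=\I(S)$ is the kernel of the action of the mapping class group $\Mod(S)$ on $H$. All representations are complex and finite dimensional. A \emph{character} is a representation of dimension one.

\subsubsection*{Magnus representations}
A nontrivial homomorphism $\chi:H\to\C^\times$ defines a local system $\C_\chi$ on $S$ and on $\bar S$. An element of $\I$ lifts uniquely to an automorphism of $\C_\chi$ which is the identity over $\partial S$. Hence $\I$ acts on
\[
 \Mt_\chi=H_1(S;\C_\chi)\qquad\text{and}\qquad M_\chi=H_1(\bar S;\C_\chi),
\]
of dimensions $2g-1$ and $2g-2$. The second is the quotient of the first by the line spanned by the class of $\partial S$. We call $M_\chi$ the \emph{Magnus representation} at $\chi$. The same definition gives an action of the stabilizer of $\chi$ in $\Mod(S)$. When $\chi$ has finite order, this action is a \emph{Prym representation} in the sense of Looijenga \cite{looijenga}.

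We say that a representation of $\I$ is \emph{standard} if it is a character, or is isomorphic to $\psi\otimes M_\chi$ for some character $\psi$ of $\I$ and some $\chi\ne1$. For $g\ge4$ the representations $\psi\otimes M_\chi$ are irreducible and pairwise nonisomorphic (Lemma \ref{magnus}).

\begin{theorem}\label{main}
For every $C>0$ there is $g_0$ such that, for $g\ge g_0$, every irreducible representation of $\I$ of dimension at most $Cg$ is standard.
\end{theorem}

\begin{remark}
(1) The Torelli groups of $\bar S$ and of $\bar S$ with a marked point are quotients of $\I$, so the theorem applies to them as well.

(2) The characters of $\I$ are known from Johnson's computation of $H_1(\I;\Z)$ \cite{johnson3}. Thus the list in the theorem is explicit.

(3) The proof yields an effective but very large $g_0$. We expect that the conclusion holds up to a dimension quadratic in $g$, where the exterior square of $M_\chi$ appears, but we do not prove this. Nor do we decide whether $\I$ or $\Mod(S)$ is linear.
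\end{remark}

\begin{corollary}\label{cor1}
Let $C\ge2$, and let $g$ be sufficiently large.
\begin{enumerate}
\item[(1)] The only dimensions at most $Cg$ in which $\I$ has irreducible representations are $1$ and $2g-2$.
\item[(2)] Every representation of $\I$ of dimension less than $2g-2$ has nilpotent image.
\item[(3)] Every unitary representation of $\I$ of dimension at most $Cg$ has abelian image.
\end{enumerate}
\end{corollary}

The next corollary applies in particular to all level subgroups at once.

\begin{corollary}\label{cor2}
Let $C\ge2$, and let $g$ be sufficiently large in terms of $C$. Let $\Gamma$ be any subgroup of finite index in $\Mod(S)$ containing $\I$, and let $V$ be a representation of $\Gamma$ of dimension at most $Cg$. Then, on some subgroup of finite index, every composition factor of $V$ is trivial, or the symplectic representation $H\otimes\C$, or a Prym representation $M_\chi$. If $\dim V<2g-2$, then the image of $\Gamma$ is finite.
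\end{corollary}

\subsection{Proof of Theorem \ref{main}}

By a \emph{subsurface} we always mean a compact connected one with a single boundary component. A \emph{handle} is a subsurface of genus $1$, and a \emph{block} is a subsurface of genus $6$. Removing from $S$ a neighbourhood of a subsurface $Y$, of $\partial S$, and of an arc joining them leaves a subsurface $Y^c$, the \emph{complement} of $Y$. Different arcs give complements which are conjugate under $\I$.

Given a representation $V$ of $\I$, we call a block $Y$ \emph{good} if every composition factor of the restriction of $V$ to $\I(Y^c)$ is standard, and \emph{bad} otherwise. Theorem \ref{main} follows from the next two results.

\begin{theorem}\label{gluing}
For every integer $C\ge1$ there is $b$ such that the following holds for all large $g$. An irreducible representation of $\I$ of dimension at most $Cg$ which has $b$ pairwise disjoint good blocks is standard.
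\end{theorem}

\begin{theorem}\label{dichotomy}
Given $b$ and $d$, the following holds for all large $g$. Let $V$ be an irreducible representation of $\I$ of dimension $n>1$. Suppose that, for every bad block $Y$, the restriction of $V$ to $\I(Y^c)$ has a composition factor of dimension greater than $n-d$. Then $V$ has $b$ pairwise disjoint good blocks.
\end{theorem}

Assume these for the moment. Fix an integer $C$, take $b$ from Theorem \ref{gluing}, put $d=6C$, and let $g_1\ge10$ be such that both theorems hold for $g>g_1$. We show by induction on $g$ that every irreducible representation $V$ of dimension $n\le C(g-g_1)$ is standard. There is nothing to prove if $g\le g_1$ or $n=1$. If $Y$ is bad, then $\I(Y^c)$ has a nonstandard composition factor in $V$. By induction its dimension exceeds $C(g-6-g_1)\ge n-d$. So Theorem \ref{dichotomy} provides $b$ disjoint good blocks, and $V$ is standard by Theorem \ref{gluing}. Since $C(g-g_1)\ge Cg/2$ for $g\ge2g_1$, and $C$ is arbitrary, Theorem \ref{main} follows. \qed

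\subsection{Outline of paper}

Section \ref{prelim} collects known facts on Torelli groups and the basic properties of Magnus representations. Section \ref{blocks} contains our substitute for the conjugacy of Dehn twists: a phenomenon which occurs on one block, and is detected by local generators, occurs on many disjoint blocks. Theorem \ref{gluing} is proved in Section \ref{sec-gluing}. In Section \ref{small} we study representations in which many elements are close to scalars. Theorem \ref{dichotomy} is proved in Section \ref{sec-dichotomy}. As in \cite{kasahara}, twisted first homology enters at the decisive step; here it is that of a subgroup of boundary pushing maps. The corollaries are proved in Section \ref{sec-cor}.

Induction on the genus through commuting subsurfaces goes back to \cite{fh,korkmaz}. The use of local generators which mostly commute is borrowed from Ershov--He \cite{eh} and Church--Ershov--Putman \cite{cep}. Lemma \ref{correction} is modelled on the self-correction of linear functions of Blum--Luby--Rubinfeld \cite{blr}. The vanishing used in Lemma \ref{nilpotent} is a crude form, uniform in $g$, of a finiteness theorem of Dimca--Hain--Papadima \cite{dhp}.

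\subsection*{Notation}
We denote a group element and the operator by which it acts by the same letter. A \emph{factor} is a composition factor, and a \emph{Magnus factor} is one of the form $\psi\otimes M_\chi$. For an operator $\gamma$ we put
\[
 \rk\gamma=\min_{\lambda\in\C}\rank(\gamma-\lambda).
\]
For a subsurface $Y$, we regard $\I(Y)$ as a subgroup of $\I$ and write $H_Y=H_1(Y;\Z)\subset H$. The Dehn twist along $a$ is $t_a$.

\section{Preliminaries}\label{prelim}

\subsection{Generalities on Torelli groups}

Our general reference is \cite{fm}. Draw $S$ as a disk with $g$ handles in a row, and join each handle by a straight arc to a point near the top of the disk. For $T\subset\{1,\dots,g\}$, let $S_T$ be a regular neighbourhood of the handles in $T$ together with their arcs, and put $\I_T=\I(S_T)$. This configuration, or its image under any mapping class, is a \emph{handle system}.

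We have $\I_T\subset\I_{T'}$ for $T\subset T'$. If $B$ is an interval disjoint from $T$, then $\I_B$ and $\I_T$ commute. Any pairwise disjoint subsurfaces are of the form $S_B$ for disjoint intervals $B$ in some handle system. A \emph{bounding pair map of genus one} is $t_at_{a'}^{-1}$, where $a$ and $a'$ are nonseparating and together bound a two-holed torus.

\begin{theorem}\label{known}
Let $g\ge3$.
\begin{enumerate}
\item[(1)] {\rm(\cite{johnson0,johnson1})} The group $\I$ is finitely generated, and is generated by the bounding pair maps of genus one.
\item[(2)] {\rm(\cite{putman}, \cite{cp}; see also \cite{cep})} For any handle system, $\I$ is generated by the subgroups $\I_T$ with $|T|=3$.
\item[(3)] {\rm(\cite{johnson0,johnson2})} The group $[\I,\I]$ is contained in the group generated by the twists along boundaries of subsurfaces of genus $1$ and $2$.
\item[(4)] {\rm(\cite{johnson3})} There is a natural isomorphism $H_1(\I;\C)\cong\Lambda^3(H\otimes\C)$. For any handle system, $H_1(\I;\Z)=\bigoplus_{|U|\le3}A_U$, in such a way that $H_1(\I_T;\Z)$ maps isomorphically onto $\bigoplus_{U\subset T}A_U$ whenever $|T|\ge3$.
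\end{enumerate}
\end{theorem}

In (4), Johnson's description of $H_1(\I;\Z)$ by trivectors and Boolean cubic polynomials gives generators which are monomials in a symplectic basis. The summand $A_U$ is generated by those involving exactly the handles in $U$.

We also use the following consequences of the change of coordinates principle and the surjectivity of $\Mod(S)\to\Sp(2g,\Z)$. Two subsurfaces $Y,Y'$ with $H_Y=H_{Y'}$ are conjugate under $\I$. Pairwise orthogonal unimodular sublattices of $H$ are the homology groups of pairwise disjoint subsurfaces.

\subsection{Boundary pushing}

For a surface $Y$ of genus $h\ge2$ with one boundary component, let $\Pi_Y\subset\I(Y)$ be the kernel of $\Mod(Y)\to\Mod(\bar Y)$. It is the fundamental group of the unit tangent bundle of $\bar Y$. Thus it is a central extension of $\pi_1(\bar Y)$ by $\langle t_{\partial Y}\rangle$, and $t_{\partial Y}^{2h-2}\in[\Pi_Y,\Pi_Y]$. The complements of a given subsurface of $Y$ are conjugate under $\Pi_Y$. We need three further standard facts.

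\begin{enumerate}
\item[(P1)] The \emph{push} of $\partial Y$ along a nonseparating simple loop is $t_at_{a'}^{-1}$, where $a$, $a'$ and $\partial Y$ bound a pair of pants. Up to conjugacy in $\I(Y)$ it depends only on the homology class $u$ of the loop, which we call the class of the push. The pushes and $t_{\partial Y}$ generate $\Pi_Y$.
\item[(P2)] Take a handle system with symplectic basis $a_i,b_i$. Let $p_i$ be the push along the loop which goes straight from the bottom of the disk to the $i$th handle, round $a_i$, and back. It commutes with $\I_T$ if $i\notin T$. A product of distinct $p_i$, taken in the order of the row, is a power of $t_{\partial Y}$ times a push of class $\sum a_i$. For two factors the exponent is $\pm1$, by the lantern relation.
\item[(P3)] If $X\subset Y$ is a subsurface, then $t_{\partial X^c}\,t_{\partial X}^{-1}\in[\Pi_Y,\Pi_Y]\langle t_{\partial Y}\rangle$, since this element pushes $\partial Y$ along a null-homologous loop.
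\end{enumerate}

\subsection{Magnus representations}

If $\chi\ne1$, there is a symplectic basis of $H$ on each member of which $\chi$ is nontrivial. Indeed, start with $\chi(a_1)\ne1$, add $a_1$ to those $a_i$ with $\chi(a_i)=1$ and correct $b_1$ accordingly, and then add $a_i$ to those $b_i$ with $\chi(b_i)=1$.

\begin{lemma}\label{magnus}
Let $g\ge4$ and $\chi\ne1$.
\begin{enumerate}
\item[(1)] The boundary line is the only nonzero proper submodule of $\Mt_\chi$. In particular $M_\chi$ is irreducible. Its dual is $M_{\chi^{-1}}$.
\item[(2)] Let $X$ be a subsurface and $\gamma\in\I(X)$. Then $(\gamma-1)\Mt_\chi$ lies in the image of $H_1(X;\C_\chi)$, and $\gamma$ acts trivially on the image of $H_1(X';\C_\chi)$ for any subsurface $X'$ disjoint from $X$. If $\chi$ is nontrivial on both $H_X$ and $H_{X^c}$, then $H_1(X;\C_\chi)$ injects into $M_\chi$.
\item[(3)] If nonseparating curves $a,a'$ together bound $N\subset S$, then $t_at_{a'}^{-1}$ acts on the image of $H_1(N;\C_\chi)$ by the scalar $\chi(a)^{\pm1}$, and trivially on the quotient by this image.
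\item[(4)] The isomorphism class of $\psi\otimes M_\chi$ determines $\psi$ and $\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two claims of (2) hold because the lift of $\gamma$ is the identity outside $X$. For the last, note that the class of $\partial S$ has nonzero cellular coordinates in every handle on which $\chi$ is nontrivial. In (3), the lift is the identity outside $N$, and is multiplication by $\chi(a)^{\pm1}$ over $N$ away from its boundary. So a bounding pair map of genus one has eigenvalues $\chi(a)^{\pm1}$, twice, and $1$, $2g-4$ times, on $M_\chi$. This gives (4), by Theorem \ref{known} (1).

We prove (1). The intersection pairing of $\Mt_\chi$ with $\Mt_{\chi^{-1}}$ has the boundary lines as kernels, which gives the duality. For a handle $X$, let $z_X\in\Mt_\chi$ and $z_X^*\in\Mt_{\chi^{-1}}$ be the classes of $\partial X$. With suitable normalization, the Picard--Lefschetz formula reads
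\begin{equation}\label{PL}
 t_{\partial X}v-v=\langle v,z_X^*\rangle z_X .
\end{equation}

Suppose $\chi$ is nontrivial on $H_X$ and on $H_{X^c}$. Choose standard generators of $\pi_1(X)$ and $\pi_1(X^c)$ on each of which $\chi\ne1$. For a generator $u$ of $\pi_1(X^c)$, let $N_u$ be the two-holed torus obtained by attaching to $X$ a band along $u$. As $\chi$ is nontrivial on both boundary curves, $H_1(N_u;\C_\chi)$ has dimension $2$ and is perfectly paired with $H_1(N_u;\C_{\chi^{-1}})$. Write $N_u$ as a neighbourhood of a chain of curves $e_1,e_2,e_3$, where $X$ is a neighbourhood of $e_1\cup e_2$ and $\chi(e_2)\ne1$. Let $X'$ be a neighbourhood of $e_2\cup e_3$. In cellular coordinates $z_X$ involves $e_1$ but not $e_3$, and $z_{X'}$ involves $e_3$ but not $e_1$. So they form a basis. As $\langle z_X,z_X^*\rangle=0$, we have $\langle z_X,z_{X'}^*\rangle\ne0$.

The spaces $H_1(N_u;\C_\chi)$ span $\Mt_\chi$. Therefore the boundary classes of handles span $\Mt_\chi$, and by \eqref{PL} the class $z_X$ generates $\Mt_\chi$ as a module. Now let $v$ lie outside the boundary line. Then $\langle v,z_X^*\rangle\ne0$ for some handle $X$. The character $\chi$ is nontrivial on $H_X$ and on $H_{X^c}$, since otherwise $z_X^*$ would lie in the boundary line. By \eqref{PL}, $v$ generates $\Mt_\chi$.
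\end{proof}

By (2), the restriction of $\psi\otimes M_\chi$ to a subsurface $X$ of genus at least $4$ has only standard factors. It has exactly one Magnus factor, given by the restrictions of $\psi$ and $\chi$, if $\chi$ is nontrivial on $H_X$, and it has none otherwise.

\section{Many disjoint blocks}\label{blocks}

\subsection{A correction lemma}

\begin{lemma}\label{correction}
There is an absolute constant $c_0$ with the following property. Let $g\ge c_0b$, and let $\mathcal B$ be an $\I$-invariant set of blocks which has no $b$ pairwise disjoint members. Then every block lies in a subsurface $Z$ of genus $42$ with a handle system for which none of the blocks $Z_T$, $|T|=6$, belongs to $\mathcal B$.
\end{lemma}

\begin{proof}
We may regard $\mathcal B$ as a set of unimodular sublattices of rank $12$ with no $b$ pairwise orthogonal members. Let $(L_0,\omega)$ be the homology of the given block. Let $L$ be the orthogonal sum of seven copies of $L_0$, four with the form $\omega$ and three with $-\omega$. The diagonal embedding $\Delta:L_0\to L$ is isometric, and we identify $L_0$ with its image. Denote the form on $L$ by $\omega$ too.

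Split each copy into six unimodular planes. For each of the $t=\binom{42}{6}$ sets $T$ of six planes, let $L_T$ be their sum. Some copy, say the $j$th, contains no plane of $T$. For $u=(u_1,\dots,u_7)\in L$, let $q_T(u)$ be the orthogonal projection of $u-\Delta(u_j)$ to $L_T$. Then $q_T$ vanishes on $L_0$ and is the identity on $L_T$.

Put $m=tb$. For each $T$, take $m$ copies $f_{T,1}(L_T),\dots,f_{T,m}(L_T)$ of $L_T$, and define an alternating form on their direct sum by
\[
 \langle f_{T,i}u,f_{T,i}v\rangle=0,\qquad
 \langle f_{T,i}u,f_{T,i'}v\rangle=-\omega(u,v)\quad(i\ne i').
\]
A lattice of rank $N$ with an alternating form embeds isometrically in a unimodular one of rank $2N$. So if $g\ge42+12mt$, we can realize $L$ and these $t$ lattices as mutually orthogonal sublattices of $H$, with $L_0$ in its given position.

For $\mathbf i=(i_T)\in\{1,\dots,m\}^t$ put
\[
 \phi_{\mathbf i}(u)=u+\sum_T f_{T,i_T}(q_Tu)\qquad(u\in L).
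\]
This is an isometric embedding which is the identity on $L_0$. If $\mathbf i$ and $\mathbf i'$ differ only in the coordinate $T$, then $\phi_{\mathbf i}(L_T)$ is orthogonal to $\phi_{\mathbf i'}(L_T)$. Hence, for a uniformly random $\mathbf i$, the probability that $\phi_{\mathbf i}(L_T)\in\mathcal B$ is less than $b/m=1/t$. So for some $\mathbf i$ this happens for no $T$. Take for $Z$ a subsurface containing the given block with $H_Z=\phi_{\mathbf i}(L)$, and a handle system realizing the $42$ planes.
\end{proof}

\subsection{Abelian and nilpotent images}

\begin{lemma}\label{abelian}
Let $V$ be a representation of $\I$.
\begin{enumerate}
\item[(1)] If $g\ge c_0b$, and there are no $b$ pairwise disjoint blocks $Y$ such that $\I(Y)$ has nonabelian image, then $\I$ has abelian image.
\item[(2)] If $\dim V\le g/3c_0$, then $\I$ has abelian image.
\item[(3)] If $g\ge6c_0$ and all factors of $V$ are characters, then $V$ is a direct sum of unipotent representations twisted by characters.
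\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Theorem \ref{known} (2), the Torelli group of a surface has abelian image as soon as the groups of the six-element subsets of one handle system do. Apply this first to the subsurfaces $Z$ of Lemma \ref{correction}, and then to $S$.

(2) Suppose that $x_i,y_i\in\I(Y_i)$ do not commute on $V$, for disjoint blocks $Y_1,\dots,Y_b$. For generic $v\in V$ and $\phi\in V^*$, the matrix $\phi((x_iy_j-y_jx_i)v)$ is diagonal and invertible. It is a difference of two matrices of rank at most $\dim V$, so $b\le2\dim V$. Now apply (1) with $b=2\dim V+1$.

(3) By (2), every extension of one character by a different one splits.
\end{proof}

\begin{lemma}\label{nilpotent}
For every integer $C\ge1$ there is $\ell$ such that the following holds for $g\ge6c_0$. If $\dim V\le Cg$ and all factors of $V$ are characters, then the $\ell$th term of the lower central series of $\I$ acts trivially on $V$.
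\end{lemma}

\begin{proof}
By Lemma \ref{abelian} (3) we may assume that $V$ is unipotent. Let $\mathfrak g$ be the Lie algebra of the Zariski closure of the image, and let $\mathfrak g^j$ denote its lower central series. The module $V$ has a filtration of length $p=6c_0C$ with quotients of dimension at most $g/3c_0$. By Lemma \ref{abelian} (2), $\mathfrak g^2$ acts trivially on these quotients. Hence all $p$-fold brackets of elements of $\mathfrak g^2$ vanish.

Let $L=\bigoplus_{j\ge1}L_j$ be the graded complex Lie algebra of the lower central series of $\I$. It is generated by $L_1=\Lambda^3(H\otimes\C)$ and maps onto $\bigoplus\mathfrak g^j/\mathfrak g^{j+1}$.

If $x,y\in L_1$ are decomposable and their $3$-planes are orthogonal, then $[x,y]=0$. Indeed, this holds when they come from disjoint subsurfaces of genus at least $3$. The kernel of the bracket on $\Lambda^2L_1$ is invariant under $\Sp(2g,\Z)$, hence under $\Sp(2g,\C)$. So it holds for generic pairs of orthogonal $3$-planes, and by continuity for all.

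Put $L'=[L,L]$. Then $L'/[L',L']$ is a module over the symmetric algebra of $L_1$, generated by $L_2$. Let $x_1,\dots,x_7\in L_1$ be decomposable, with linearly independent $3$-planes. Choose a basis of $H\otimes\C$ in which each vector is orthogonal to all but at most one of these $3$-planes. If $x,y\in L_1$ are monomials in this basis, then some $x_i$ commutes with both, and so annihilates $[x,y]$. Thus $x_1\cdots x_7$ annihilates $L_2$ in this module. Such products span $\operatorname{Sym}^7L_1$. Therefore $L'/[L',L']$ is concentrated in degrees at most $8$.

The $j$th lower central quotient of $L'$ is then concentrated in degrees at most $8j$. So $L_{8p}$ is spanned by $p$-fold brackets of elements of $L'$. It follows that $\mathfrak g^{8p}=\mathfrak g^{8p+1}$, and hence $\mathfrak g^{8p}=0$. Take $\ell=8p$.
\end{proof}

\section{Gluing Magnus representations}\label{sec-gluing}

In this section we prove Theorem \ref{gluing}. Let $\ell$ be given by Lemma \ref{nilpotent} for the constant $2C$, and fix
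\[
 b>\max\{3\ell,\ 4C(C^2+1)+10\}.
\]
Choose a handle system in which the good blocks are $S_{B_1},\dots,S_{B_b}$, for intervals $B_j$. For a proper subset $U$ of $\{1,\dots,b\}$, let $T(U)$ be the complement of $\bigcup_{j\notin U}B_j$, and put $G_U=\I_{T(U)}$. All factors of $V$ under $G_U$ are standard. Let $m(U)$ be the number of Magnus factors. It is nondecreasing in $U$. For large $g$ each Magnus factor has dimension greater than $g$, so $m(U)\le C$.

\subsection{The case without Magnus factors}

Suppose $m(U)=0$ for all $U$. An $\ell$-fold commutator of elements of the groups $\I_T$, $|T|=3$, involves fewer than $b$ handles, and so lies in some $G_U$. By Lemma \ref{nilpotent} it acts trivially. Hence the image of $\I$ is nilpotent. Likewise the commutator of any two such generators acts unipotently. In a nilpotent linear group the unipotent elements form a normal subgroup. Thus $[\I,\I]$ acts unipotently, and hence trivially, as $V$ is irreducible. So $V$ is a character.

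\subsection{Choice of a submodule}

Now suppose that $m(U)\ge1$ for some $U$. The character $\chi$ of a Magnus factor is nontrivial on $T(\emptyset)$ or on some $B_j$, so we may take $|U|\le1$.

In a module with standard factors, call a submodule a \emph{core} if it is minimal among the submodules having a Magnus factor. A core has a unique maximal submodule, all of whose factors are characters. A module with exactly one Magnus factor contains exactly one core.

\begin{lemma}\label{stable}
There are $U_0$ with $|U_0|\le b-5$ and a $G_{U_0}$-core $K\subset V$ such that, whenever $U\supset U_0$ and $|U\smallsetminus U_0|\le4$, the $G_U$-submodule $K_U$ generated by $K$ is a $G_U$-core.
\end{lemma}

\begin{proof}
Let $N_U$ be the largest $G_U$-submodule of $V$ without Magnus factors. The $G_U$-cores correspond bijectively to the simple submodules of $V/N_U$. Put
\[
 \Phi(U)=\sum_\tau\bigl(\dim\Hom_{G_U}(\tau,V/N_U)\bigr)^2\le C^2,
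\]
where $\tau$ runs over the isomorphism classes of simple $G_U$-modules.

Let $U\subset U'$ and $m(U)=m(U')$. Each Magnus factor $\tau'$ of $V$ under $G_{U'}$ then has exactly one Magnus factor $\tau$ under $G_U$; we write $\tau'\mapsto\tau$. We have $N_{U'}\subset N_U$. Restricting a homomorphism to the $G_U$-core of $\tau'$, and passing to $V/N_U$, gives a linear map
\[
 \bigoplus_{\tau'\mapsto\tau}\Hom_{G_{U'}}(\tau',V/N_{U'})\longrightarrow\Hom_{G_U}(\tau,V/N_U).
\]
It is injective, because $N_U/N_{U'}$ has no Magnus factor under $G_U$. Hence $\Phi(U')\le\Phi(U)$. If equality holds, then for each $\tau$ in the socle of $V/N_U$ a single summand maps bijectively. In that case every $G_U$-core lies in a $G_{U'}$-core, which it generates.

Start with $|U|\le1$ and $m(U)\ge1$. Add at most four elements to $U$ whenever this changes the pair $(m,\Phi)$. At each step $m$ increases, or $m$ is unchanged and $\Phi$ decreases. So the process stops after at most $C(C^2+1)$ steps, at a set $U_0$. Any $G_{U_0}$-core will serve as $K$.
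\end{proof}

Call $U$ \emph{admissible} if it is as in the lemma. Let $Q_U$ be the maximal submodule of $K_U$, and write $K_U/Q_U\cong\psi_U\otimes M_{\chi_U}$. The $K_U$ are nested. By Lemma \ref{magnus} (4), the $\psi_U$ and the $\chi_U$ are compatible with restriction. In particular the $\chi_U$ are restrictions of a single $\chi:H\to\C^\times$, which is nontrivial on $T(U_0)$.

\begin{lemma}\label{radical}
Every factor of $Q_U$ is isomorphic to $\psi_U$.
\end{lemma}

\begin{proof}
Write $\psi=\psi_U$. If the claim fails, then by Lemma \ref{abelian} (3) the module $K_U$ has a quotient $X$ which is an extension of $\psi\otimes M_{\chi_U}$ by a character $\psi'\ne\psi$. By Lemma \ref{correction}, there are five disjoint blocks in $S_{T(U)}$ supporting elements $\gamma_1,\dots,\gamma_5$ with $\psi'(\gamma_i)\ne\psi(\gamma_i)$.

For $i\ne j$, the operator $(\gamma_i-\psi(\gamma_i))(\gamma_j-\psi(\gamma_j))$ vanishes on $\psi\otimes M_{\chi_U}$, by Lemma \ref{magnus} (2). On $X$ it is therefore a nonzero multiple of a projection onto the line $\psi'$. These projections commute and have the same image, so they coincide. In a handle system adapted to the five blocks, every triple of handles misses two of them. By Theorem \ref{known} (2), the projection commutes with $G_U$. So $X$ splits, which is impossible for a quotient of a core.
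\end{proof}

\subsection{Construction of the isomorphism}

Change the handle system by a mapping class supported in $S_{T(U_0)}$, so that $\chi$ is nontrivial on every handle in $T(U_0)$. This does not change the groups $G_U$ for $U\supset U_0$. Fix $T_*\subset T(U_0)$ with $|T_*|=4$, and consider the sets $T\supset T_*$ with $|T|\le8$.

Each such $T$ lies in $T(U)$ for an admissible $U$. Let $K_T$ be the unique $\I_T$-core in $K_U$, and let $\psi_T$ be the restriction of $\psi_U$ to $\I_T$. Both are independent of $U$, and $K_T\subset K_{T'}$ for $T\subset T'$. Put $\Mt_T=H_1(S_T;\C_\chi)\subset\Mt_\chi$.

We claim that $K_T\cong\psi_T\otimes\Mt_T$. Choose a handle in $T(U_0)\smallsetminus T$ and a simple curve $y$ in it with $\chi(y)\ne1$. Let $\delta\in G_U$ be a bounding pair map whose two curves are homologous to $y$ and bound a pair of pants with $\partial S_T$. It commutes with $\I_T$, so it preserves $K_T$. Since $K_T$ is indecomposable, $\delta$ has a single eigenvalue on it. By Lemma \ref{magnus} (3), this eigenvalue is $\psi_U(\delta)\chi(y)^{\pm1}$. On $Q_U$ the only eigenvalue is $\psi_U(\delta)$, by Lemma \ref{radical}. Hence $K_T\cap Q_U=0$, and $K_T$ is isomorphic to the $\I_T$-core of $K_U/Q_U$. By Lemma \ref{magnus} (1) and (2), this core is $\psi_T\otimes\Mt_T$. The claim follows.

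Thus there is an isomorphism $f_T:\psi_T\otimes\Mt_T\to K_T$. By Lemma \ref{magnus} (1) it is unique up to a scalar. Normalize it so that it extends a fixed $f_{T_*}$. Then $f_{T'}$ extends $f_T$ whenever $T\subset T'$.

The space $\Mt_T$ is the kernel of the cellular boundary map $\bigoplus_{i\in T}\C^2\to\C$, which is already surjective on the coordinates in $T_*$. Hence
\[
 \Mt_\chi/\Mt_{T_*}=\bigoplus_{i\notin T_*}\Mt_{T_*\cup\{i\}}/\Mt_{T_*},
\]
and the same holds for each $\Mt_T$ with $i$ running over $T\smallsetminus T_*$. So there is a linear map $f:\Mt_\chi\to V$ which extends all the $f_T$.

Let $\gamma\in\I_{T_1}$ with $|T_1|=3$, and put $\psi(\gamma)=\psi_{T_*\cup T_1}(\gamma)$. Using $T=T_*\cup T_1\cup\{i\}$ for each $i$, we obtain
\[
 \gamma\circ f=\psi(\gamma)\,f\circ\gamma .
\]
These elements generate $\I$, and $f\ne0$. So $\psi$ extends to a character of $\I$, and $f$ is a nonzero homomorphism $\psi\otimes\Mt_\chi\to V$. As $V$ is irreducible, Lemma \ref{magnus} (1) gives $V\cong\psi\otimes M_\chi$. This proves Theorem \ref{gluing}. \qed

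\section{Elements of small rank}\label{small}

The first lemma says that small subspaces attached to disjoint parts of the surface are almost independent.

\begin{lemma}\label{independence}
Let $W$ be an irreducible representation of $\I$ with $\dim W>qr$. Fix a handle system and disjoint sets of handles $B_1,B_2,\dots$. Let $E_i\subset W$ be subspaces of dimension at most $r$ such that $E_i$ is invariant under $\I_T$ for every triple $T$ disjoint from $B_i$. Then a subspace $Q$ of dimension at most $q$ meets $E_i$ nontrivially for fewer than $q(3qr+4)$ indices $i$.
\end{lemma}

\begin{proof}
Put $s=3qr+4$, and suppose there are nonzero vectors $w_i\in E_i\cap Q$ for $sq$ indices. Choose a set $J_1$ of indices whose vectors form a basis of the span of all the $w_i$. Remove it, choose $J_2$ in the same way among the remaining indices, and continue up to $J_s$. The successive spans are nested and nonzero. So the spaces $F_j=\sum_{i\in J_j}E_i$, of dimension at most $qr$, have a nonzero common vector.

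For nonempty $A\subset\{1,\dots,s\}$ put $F_A=\bigcap_{j\in A}F_j$. Start with the whole set, and delete at most three elements from $A$ whenever this enlarges $F_A$. After fewer than $qr$ steps we reach $A$, with $|A|\ge4$, for which no such deletion changes $F_A$. For a triple $T$, the group $\I_T$ preserves all but at most three of the $F_j$. Hence it preserves $F_A$. So $F_A$ is a nonzero proper submodule of $W$, a contradiction.
\end{proof}

An \emph{isotropic family} is a basis of an isotropic direct summand of $H$.

\begin{lemma}\label{scalar}
Given $b$ and $r$, the following holds for all large $g$. Let $W$ be an irreducible representation of $\I$. Suppose that every isotropic family of $b$ classes contains one whose pushes $p$ satisfy $\rk p\le r$ on $W$. Then $\Pi_S$ acts on $W$ by scalars.
\end{lemma}

\begin{proof}
We may assume $\dim W>1$. By Lemma \ref{abelian} (2), $\dim W$ is then as large as we please. The central element $t_{\partial S}$ acts by a scalar.

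We first show that an isotropic family contains fewer than $M$ classes with nonscalar pushes, for some $M$ depending only on $b$ and $r$. Take such classes as the first basis vectors $a_i$ of a handle system, and let $p_i$ be as in (P2). After discarding fewer than $b$ indices, we can multiply $p_i$ by a scalar to obtain $y_i$ with $1\le\rank(y_i-1)\le r$.

Let $E_i\subset W$ and $E_i^*\subset W^*$ be the images of $y_i-1$ and of its transpose. Lemma \ref{independence} applies to both families. If $M$ is large, we can therefore choose $b(r+1)$ indices one at a time so that the chosen $E_i$ are linearly independent, and so are the chosen $E_i^*$.

Take any $r+1$ of the chosen indices, number them $0,\dots,r$ in order, and put $y=y_0\cdots y_r$. Then
\[
 y-1=\sum_{i=0}^r(y_i-1)\,y_{i+1}\cdots y_r .
\]
By the independence of the $E_i$, the kernel of $y-1$ is $\bigcap_i\ker(y_i-1)$. By the independence of the $E_i^*$, its codimension lies between $r+1$ and $r(r+1)$. As $\dim W$ is large, $\rk y>r$. By (P2), $y$ is a scalar multiple of a push of class $a_0+\dots+a_r$. Dividing the chosen indices into $b$ groups, we obtain an isotropic family which contradicts the hypothesis. So $M$ exists.

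Now let $u$ be any primitive class, and take a handle system with $a_1=u$. Both $(a_i)_{i\ge2}$ and $(a_1+a_i)_{i\ge2}$ are isotropic families. If $g>2M+1$, there is $i$ for which the pushes of classes $a_i$ and $a_1+a_i$ are both scalar. By (P2), so is $p_1$. The lemma follows from (P1).
\end{proof}

\section{A dichotomy of representations}\label{sec-dichotomy}

We now prove Theorem \ref{dichotomy}. Suppose to the contrary that $V$ has no $b$ pairwise disjoint good blocks. In this section \emph{bounded} means bounded in terms of $b$ and $d$ only. By Lemma \ref{abelian} (2) we have $n>g/3c_0$, so $n$ exceeds any bounded quantity when $g$ is large.

\subsection{Normalization}

Let $Y$ be a bad block, and let $\gamma$ commute with $\I(Y^c)$. The factor of dimension greater than $n-d$ occurs only once, so $\gamma$ induces a scalar $\lambda$ on it. The submodule $\im(\gamma-\lambda)$ does not have this factor. Hence
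\begin{equation}\label{rank}
 \rk\gamma<d\qquad\text{if $Y$ is bad and $\gamma$ commutes with $\I(Y^c)$.}
\end{equation}

\begin{lemma}\label{normalize}
After twisting $V$ by a character, there is a bounded $r$ such that $\rank(\gamma-1)\le r$ for every $\gamma\in\I$ supported in a block.
\end{lemma}

\begin{proof}
Apply Lemma \ref{correction} to the set of good blocks. Every block $Y$ lies in a subsurface $Z$ such that $\I(Z)$ is generated by a bounded number of elements supported in bad blocks; here we use Theorem \ref{known} (1) and (2). By \eqref{rank}, these elements have a common eigenspace of bounded codimension $r$. So $\I(Y)$ acts by a character $\psi_Y$ on a subspace of codimension at most $r$. As $n>2r$, the value $\psi_Y(\gamma)$ depends only on $\gamma$.

For any handle system, Theorem \ref{known} (4) now gives a unique character $\psi$ of $\I$ which agrees with $\psi_{S_T}$ whenever $|T|=6$. Change the handle system by a twist supported in $S_U$ with $|U|\le2$. For a triple $T$, the new group $\I_T$ lies in the old group $\I_{T\cup U}$, so $\psi$ does not change. Such twists generate $\Mod(S)$. Hence $\psi$ agrees with $\psi_Y$ for every block $Y$, and we twist by $\psi^{-1}$.
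\end{proof}

Twisting does not affect which blocks are good. From now on we assume the conclusion of this lemma.

\begin{lemma}\label{trivial}
Let $R$ be the complement of a handle. Then $\I(R)$ acts trivially on every $\I(R)$-submodule $N$ of $V$, or of $V^*$, of bounded dimension.
\end{lemma}

\begin{proof}
Let $Y_1,Y_2,\dots$ be disjoint blocks in $R$, and suppose that $\gamma_i\in\I(Y_i)$ acts nontrivially on $N$. Then $E_i=\im(\gamma_i-1)$ meets $N$ nontrivially. By Lemma \ref{independence}, the number of these blocks is bounded. By Lemma \ref{correction}, applied in $R$, every block of $R$ acts trivially on $N$.
\end{proof}

\subsection{Pushing a handle}

The classes of an isotropic family of size $b$ lie in disjoint blocks, one of which is bad. By \eqref{rank} and Lemma \ref{scalar}, \emph{the group $\Pi_S$ acts on $V$ by scalars}. Let $\lambda(u)$ be the scalar by which a push of class $u$ acts.

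Let $D$ be a handle and $R=D^c$. The images of $\I(R)$ and $\Pi_R$ in $\operatorname{GL}(V)$ do not depend on the choice of the complement. By (P3),
\begin{equation}\label{eps}
 t_{\partial R}=\varepsilon\,t_{\partial D}\quad\text{on $V$},
\end{equation}
where $\varepsilon$ is a power of the scalar $t_{\partial S}$. It does not depend on $D$, because the elements $t_{\partial R}t_{\partial D}^{-1}$ are all conjugate in $\Mod(S)$.

Let $\delta$ be a bounding pair map of genus one whose two-holed torus contains $D$, and let $\pm u$ be the class of its curves. We say that $\delta$ is a bounding pair map \emph{around $D$}. Sliding one of its curves over $\partial S$ turns $\delta$ into a push $p\in\Pi_R$, for a suitable choice of $R$, and every push in $\Pi_R$ arises in this way. So
\begin{equation}\label{push}
 p=\lambda(u)^{\pm1}\delta\quad\text{on $V$}.
\end{equation}

\begin{lemma}\label{degenerate}
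Suppose that the handle $D$ lies in a bad block. Then $\Pi_R$ has abelian image, and there is a subspace $N_D\subset V$ with the following properties.
\begin{enumerate}
\item[(1)] The group $\I(R)$ acts trivially on $N_D$.
\item[(2)] If $\delta$ is a bounding pair map around $D$ of class $u$, then $\im(\delta-1)\subset N_D$, and $\delta$ acts on $N_D$ by $\lambda(u)^{\mp1}$.
\item[(3)] We have $\im(t_{\partial D}-1)\subset N_D$, and $t_{\partial D}$ acts on $N_D$ by $\varepsilon^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $R$ contains the complement of the bad block. Then $V$ has an $\I(R)$-factor $W$ of dimension greater than $n-d$. The other factors are characters, by Lemma \ref{abelian} (2). The factor $W$ is not standard, since otherwise the block would be good.

By \eqref{push} and Lemma \ref{normalize}, every push $p\in\Pi_R$ has $\rk p\le r$. By Lemma \ref{scalar}, applied to $R$, the group $\Pi_R$ acts on $W$ by a character $\kappa$. Thus $\Pi_R$ acts by scalars on every $\I(R)$-factor of $V$.

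Let $\mathcal A\subset\End(V)$ be the linear span of the image of $\Pi_R$, and let $\mathcal J$ be its radical. The group $\I(R)$ acts on $\mathcal A$ by conjugation, and trivially on $\mathcal A/\mathcal J$. We compute the factors of $\mathcal A$ in two ways.

First, the elements of $\mathcal A$ preserve a composition series of $V$ and act by scalars on $W$. So every factor of $\mathcal A$ is a character, or a twist of $W$ or of $W^*$, and at most $d^2+1$ of the factors are characters.

Second, let $\alpha,\beta$ be characters of $\Pi_R$ occurring in $V$. They are invariant under $\I(R)$. Let $\mathfrak m_\alpha,\mathfrak m_\beta$ be their kernels in $\C[\Pi_R]$. The $(\alpha,\beta)$-component of $\mathcal J/\mathcal J^2$ is an equivariant quotient of
\[
 (\mathfrak m_\alpha\cap\mathfrak m_\beta)/\mathfrak m_\alpha\mathfrak m_\beta\cong H_1(\Pi_R;\C_\theta),\qquad\theta=\beta/\alpha .
\]
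This group vanishes if $\theta(t_{\partial R})\ne1$. Otherwise it maps onto $H_1(\bar R;\C_\theta)$ with kernel of dimension at most one. So every factor of $\mathcal J/\mathcal J^2$ is standard.

Neither $W$ nor $W^*$ is standard, so all factors of $\mathcal J/\mathcal J^2$ are characters. The same then holds for $\mathcal J^k/\mathcal J^{k+1}$, which is a quotient of $(\mathcal J/\mathcal J^2)^{\otimes k}$. By the first computation, $\dim\mathcal A\le d^2+1$.

Let $\mathfrak m\subset\mathcal A$ be the kernel of $\kappa$, and put $N_D=\mathfrak mV$. Each element of $\mathfrak m$ has rank at most $2d$. So $N_D$ is an $\I(R)$-submodule of bounded dimension, and (1) follows from Lemma \ref{trivial}. The same argument applies to $V^*$. Thus
\[
 (\gamma-1)\mathfrak m=0=\mathfrak m(\gamma-1)\qquad(\gamma\in\I(R)),
\]
so that $\I(R)$ centralizes $\mathcal A$. In particular $\Pi_R$ has abelian image.

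Finally, $\delta$ and $t_{\partial D}$ differ from the identity by operators of rank at most $r<\dim W$. So \eqref{push} and \eqref{eps} give $\delta=p/\kappa(p)$ with $\kappa(p)=\lambda(u)^{\pm1}$, and $t_{\partial D}=t_{\partial R}/\kappa(t_{\partial R})$ with $\kappa(t_{\partial R})=\varepsilon$. Since $p$ and $t_{\partial R}$ lie in $\I(R)$, (2) and (3) follow from (1).
\end{proof}

\subsection{Proof of Theorem \ref{dichotomy}}

We obtain a contradiction for either value of the alternative $\varepsilon=1$ or $\varepsilon\ne1$.

\subsubsection*{The case $\varepsilon=1$}
Let $Y$ be a bad block and $D\subset Y$ a handle. By Lemma \ref{degenerate} (3), $t_{\partial D}=t_{\partial R}$ acts unipotently. It has finite order on $V$, since $\Pi_R$ has abelian image. So it acts trivially.

Let $X\subset Y$ have genus two, and write it as the boundary sum of handles $D$ and $E$. We may take $X^c$ to be the complement of $E$ in $R=D^c$. By (P3) in $R$, the twist $t_{\partial X^c}$ acts trivially. By (P3) in $S$, the twist $t_{\partial X}$ acts by a scalar.

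By Theorem \ref{known} (3), $[\I(Y),\I(Y)]$ acts by scalars, and these are equal to $1$ by Lemma \ref{normalize}. So $\I(Y)$ has abelian image for every bad block $Y$. By Lemma \ref{abelian} (1), $\I$ has abelian image. This contradicts $n>1$.

\subsubsection*{The case $\varepsilon\ne1$}
Here $t_{\partial S}$ acts nontrivially. Call a primitive class $u$ \emph{null} if $\lambda(u)=1$. By (P2),
\begin{equation}\label{sumfree}
 \text{if $u,v$ is an isotropic family, then $u$, $v$, $u+v$ are not all null.}
\end{equation}

By a \emph{chain of classes} we mean a basis $u_1,u_2,u_3$ of a direct summand of $H$ with $\langle u_1,u_2\rangle=\pm1$, $\langle u_2,u_3\rangle=\pm1$ and $\langle u_1,u_3\rangle=0$. The homology of every block contains a chain of non-null classes. To see this, choose a non-null $u$ by \eqref{sumfree}, a class $w$ with $\langle u,w\rangle=1$, and unimodular sublattices $X_1,X_2$ of rank $4$ orthogonal to $u$, to $w$ and to each other. If there are primitive $x_j\in X_j$ with $w+x_j$ non-null for $j=1,2$, take $w+x_1,u,w+x_2$. Otherwise, for one $j$, the class $w+x$ is null for every primitive $x\in X_j$. Complete such an $x$ to an isotropic family $x,x'$ in $X_j$, and apply \eqref{sumfree} to $x$ and $w+x'$. This shows that every primitive $x\in X_j$ is non-null, and we take any chain in $X_j$.

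Next we show that every bad block contains a handle $D$ with $N_D=0$. Take a nonseparating chain of simple closed curves $e_1,\dots,e_5$ in the block, oriented so that $\langle e_k,e_{k+1}\rangle=1$. Let $D_k$ be a neighbourhood of $e_k\cup e_{k+1}$, and let $\delta_k$ be the bounding pair map given by a neighbourhood of $e_k\cup e_{k+1}\cup e_{k+2}$. The classes $e_k+e_{k+2}$ of $\delta_1,\delta_2,\delta_3$ form a chain. The symplectic group is transitive on chains up to signs, so we may assume that these classes are non-null. The map $\delta_k$ is around both $D_k$ and $D_{k+1}$. Hence Lemma \ref{degenerate} (2) gives
\[
 N_{D_k}=\im(\delta_k-1)=N_{D_{k+1}}\qquad(k=1,2,3).
\]
The handles $D_1$ and $D_4$ are disjoint. So $t_{\partial D_4}$ acts trivially on $N_{D_1}$, while it acts by $\varepsilon^{-1}\ne1$ on $N_{D_4}$. Therefore $N_{D_1}=0$.

Now remove from $S$ a maximal disjoint family of good blocks. It has fewer than $b$ members, and every block in what remains is bad. From the remainder, remove handles with $N_D=0$ one at a time, until a subsurface of genus $5$ is left. By \eqref{sumfree}, this subsurface contains a curve of non-null class $u$. Complete the removed handles to a handle system in which this curve lies in one handle.

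A push of $\partial S$ along the curve is a product of $g-1$ bounding pair maps of genus one, one around each of the other handles. Those around a handle with $N_D=0$ act trivially. At most $6b+5$ remain, and each differs from the identity by an operator of rank at most $r$. Hence the nonzero scalar $\lambda(u)-1$ has rank at most $(6b+5)r<n$ on $V$. This contradiction completes the proof of Theorem \ref{dichotomy}, and with it that of Theorem \ref{main}. \qed

\section{Proofs of the corollaries}\label{sec-cor}

\begin{proof}[Proof of Corollary \ref{cor1}]
Part (1) follows from Theorem \ref{main} and Lemma \ref{magnus}. In (2) all factors are characters, and Lemma \ref{nilpotent} applies. A unitary representation is semisimple. It has no Magnus factor, because by \eqref{PL} some separating twist acts on $M_\chi$ as a nontrivial unipotent operator. This gives (3).
\end{proof}

For Corollary \ref{cor2} we use three known results, valid for large $g$.
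\begin{enumerate}
\item[(a)] Every representation of a finite index subgroup of $\Sp(2g,\Z)$ agrees, on a further subgroup of finite index, with an algebraic representation of $\Sp(2g,\C)$ (Bass--Milnor--Serre \cite{bms}).
\item[(b)] A finite index subgroup of $\Mod(S)$ containing $\I$ has finite abelianization (Hain \cite{hain}).
\item[(c)] The same holds for a finite index subgroup containing $[\I,\I]$ (Ershov--He \cite{eh}).
\end{enumerate}

\begin{proof}[Proof of Corollary \ref{cor2}]
Suppose first that $V$ is irreducible. By Clifford's theorem, its restriction to $\I$ is semisimple. By Theorem \ref{main}, each isotypic component has type $\psi\otimes M$, where $M=\C$ or $M=M_\chi$. A subgroup $\Gamma_1\supset\I$ of finite index preserves every component, and so fixes every $\psi$ and $\chi$. The coinvariants of $\Gamma_1$ in $H$ are finite, so $\chi$ has finite order. The action on $M$ extends to $\Gamma_1$. The component is therefore $M\otimes U$, where $U$ is a representation of $\Gamma_1$ on which $\I$ acts by the character $\psi$.

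Apply (a) to the action of $\Gamma_1/\I$ on $\End(U)$. On a subgroup $\Gamma_2\supset\I$ of finite index, the projective representation $U$ extends to $\Sp(2g,\C)$. This group is simply connected, so on $\Gamma_2$ the module $U$ is an algebraic representation twisted by a character. The character has finite order by (b), and its kernel contains $[\I,\I]$.

An irreducible algebraic representation other than $\C$ and $H\otimes\C$ has dimension at least $2g^2-g-1>Cg$. Also $\dim(M_\chi\otimes H)>Cg$. So on the intersection of these kernels, every factor of $V$ is $\C$, $H\otimes\C$ or $M_\chi$. Here $M_\chi$ remains irreducible for the following reason. The subgroup contains a power of every separating twist, and the proof of Lemma \ref{magnus} (1) works equally with such powers.

For general $V$, apply this to each of its factors. We obtain a subgroup of finite index which contains $[\I,\I]$ and has the required property. If $\dim V<2g-2$, this subgroup acts unipotently. By (c) it has no nontrivial unipotent image, so the image of $\Gamma$ is finite.
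\end{proof}

\end{document}
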